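\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Diff}{{\cal D}iff}
\newcommand{\Met}{{\cal M}et}
\newcommand{\Vect}{{\rm Vect}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\im}{{\rm im}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\BG}{B\overline{\Gamma}_q}
\newcommand{\proof}{\noindent{\it Proof.$\:\:$}}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\bigskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\begin{document}

\title{Asymptotic independence of the Gelfand--Fuks classes and growth of the cohomology of $\Diff(S^{2n-1})$}
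\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is an open problem whether the Gelfand--Fuks classes of foliations and of foliated sphere bundles are linearly independent. We prove two asymptotic forms of this statement in odd codimension $q=2n-1$.

In degrees up to $cq^2/(\log q)^2$ the relations between the secondary classes of foliations form a subspace of relative dimension $O(q^{-1/2})$. The Gelfand--Fuks cohomology of $S^q$ grows exponentially with the degree, and the part detected by foliated $S^q$-products has the same growth rate up to a factor $1-O(1/q)$.

We also show that for every $n\ge 2$ the image of the continuous cohomology of $\Diff(S^{2n-1})$ in the cohomology of the discrete group grows exponentially.
\end{abstract}

\section{Introduction}

Let $q=2n-1\ge 3$, let $S=S^q$, and let $\Diff(S)$ be the group of orientation preserving diffeomorphisms of $S$. Homology and cohomology have real coefficients throughout.

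The total space of a flat $S$-bundle carries a foliation of codimension $q$. The characteristic classes of foliations come from the differential algebra
$$W_q=\Lambda(h_1,\dots,h_q)\otimes\R[s_1,\dots,s_q]/(\deg>2q)\ ,\qquad \deg s_i=2i\ ,\quad dh_i=s_i\ ,$$
and from its subalgebra $WO_q$, in which only the $h_i$ with odd $i$ are kept. Here $s_i$ stands for the trace of the $i$-th power of the curvature of a Bott connection. There are characteristic maps \cite{botthaefliger}
$$\Delta:H^*(WO_q)\rightarrow H^*(B\Gamma_q)\ ,\qquad \Delta:H^*(W_q)\rightarrow H^*(\BG)\ ,$$
$$\chi:H^*(\Vect(S))\rightarrow H^*(B\overline{\Diff}(S))\ .$$
We use the following notation:
\begin{itemize}
\item $B\Gamma_q$ classifies smooth Haefliger structures of codimension $q$, and $\BG$ classifies those with framed normal bundle,
\item $H^*(\Vect(S))$ is the Gelfand--Fuks cohomology of the Lie algebra of vector fields on $S$,
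\item $B\overline{\Diff}(S)$ classifies foliated $S$-products, i.e.\ flat structures on trivial $S$-bundles.
\end{itemize}

The central question about these maps is whether they are injective. For the circle, Morita \cite{morita} proved that the whole continuous cohomology of the diffeomorphism group injects into the cohomology of the discrete group. In higher dimensions one knows that particular families of classes are independent.

Bunke \cite{bunke} used higher analytic torsion forms on the space of metrics to construct classes in $H^{4k}_c(\Diff(S))$. By restricting to lattices in $SU(n,1)$ he showed that for $0<2k\le n$ they are nontrivial on the discrete group $\Diff(S)^\delta$. Nariman \cite{nariman} proved that all monomials in the Euler and Pontryagin classes are nontrivial on $\Diff(S)^\delta$, and Prigge \cite{prigge24} proved their independence for $S^3$. These classes generate algebras of polynomial growth.

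Independent secondary classes were found by Kamber and Tondeur \cite{kambertondeur} and by Heitsch \cite{heitsch}, among others. Hurder \cite{hurder81a}, \cite{hurder81b} multiplied them by the $h_i$ with even $i$, realized classes of degree $2q+1$ on spheres, and detected Whitehead products of these spheres. His paper \cite{hurder23} surveys these results and applies them to diffeomorphism groups.

We do not settle the injectivity question. We show that it has a positive answer asymptotically as $q\to\infty$, in two different senses. The first concerns the proportion of independent classes. For comparison, $H^*(W_q)$ lives in degree $0$ and in degrees between $2q+1$ and $q^2+2q$.

\begin{theorem}\label{theo1}
There are constants $c,C>0$ such that for all odd $q\ge3$ and all $k$ with $2q+1\le k\le cq^2/(\log q)^2$ we have
$$\dim\left(\ker\Delta\cap H^{\le k}(W_q)\right)\le \frac{C}{\sqrt q}\,\dim H^{\le k}(W_q)\ .$$
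The same estimate holds for $WO_q$. In that case it even holds for the map $H^*(WO_q)\rightarrow H^{*-q}(\Diff^\omega(S)^\delta)$ given by integration over the fibre of real analytic flat sphere bundles.
\end{theorem}

For a graded vector space $H$ we define the growth rate
$$\gamma(H):=\limsup_{k\to\infty}\frac1k\log\dim H^k\ .$$
The next theorem replaces the lower bound of \cite{bunke} by an exponential one. Let $N$ be the number of partitions of $2n-1$ into parts of size at most $n$. Note that $N\ge 2$.

\begin{theorem}\label{theo2}
For every $n\ge2$ the image of $H^*_c(\Diff(S))\rightarrow H^*(\Diff(S)^\delta)$ has growth rate at least $(\log N)/2q$.
\end{theorem}

Our main result says that foliated products account for asymptotically the full growth rate of the Gelfand--Fuks cohomology.

\begin{theorem}\label{theo3}
There is a constant $C$ such that for all odd $q\ge 3$
$$\left(1-\frac Cq\right)\gamma\left(H^*(\Vect(S))\right)\ \le\ \gamma(\im\,\chi)\ \le\ \gamma\left(H^*(\Vect(S))\right)\ .$$
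As $q\to\infty$ both growth rates are asymptotic to $\frac{\pi}{4}\left(1+\sqrt{2/3}\right)q^{-1/2}$.
\end{theorem}

We close the introduction with an outline of the proofs. We use Heitsch's flat sphere bundles, with one large block $SL(2m,\R)$ and many blocks $SL(2,\R)$. The large block supplies Borel classes, which represent the $h_i$ with odd $i\ge3$. The small blocks supply parameters, which separate the polynomials in the $s_j$. The two kinds of blocks compete for the $2n$ available dimensions, so only some monomials are reached. A counting argument shows that in the range of Theorem \ref{theo1} these are almost all of them.

For Theorem \ref{theo3} the classes have to be realized on spheres, so that Whitehead products can be formed. The classes which govern the growth rate lie beyond the range of the rational Hurewicz theorem. We therefore replace lattices by groups of rational matrices. By a theorem of Borel and Yang the total space of the frame bundle then has the cohomology of a product of odd spheres, and this forces the relevant cycles in $\BG$ to be spherical. The Mather--Thurston theorem finally converts a wedge of spheres in $\BG$ into foliated $S$-products.

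\section{Secondary classes of flat sphere bundles}\label{sec2}

In this section we compute secondary classes of a family of flat sphere bundles. The bundles and the method of computation are due to Heitsch \cite{heitsch}. We include the proof of the formula that we need.

For a set $I$ of indices and a partition $J$ we write $h_I=\prod_{i\in I}h_i$ and $s_J=\prod_{j\in J}s_j$. Let $|J|$ be the sum of the parts of $J$, and put $w(I)=\sum_{i\in I}(2i-1)$. If $I\subset\{2,\dots,q\}$ and $|J|=q$, then $h_1h_Is_J$ is a cocycle of degree $2q+1+w(I)$. The product of any two such cocycles is zero.

\begin{ddd}
Let $I\subset\{2,\dots,q\}$ and $|J|=q$. Let $i$ be the largest odd element of $I\cup\{1\}$ and $j$ the largest part of $J$. We call $h_1h_Is_J$ admissible if $i+2j\le q+2$.
\end{ddd}

Fix $1\le m\le n$ and put $r=n-m$. We write $V=\R^{2n}=V_0\oplus\dots\oplus V_r$ with $V_0=\R^{2m}$ and $V_j=\R^2$ for $j\ge1$. Let $G=SL(2m,\R)\times SL(2,\R)^r$. Its symmetric space $D$ is the space of metrics on $V$ for which the blocks are orthogonal and have the standard volume forms.

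The trivial bundle $D\times V$ has a tautological metric. We write its trivial connection as $\nabla^u+a$, where $\nabla^u$ is metric and $a=\bigoplus a_j$ is selfadjoint. Then
$$\tr\, a_j=0\ ,\qquad \nabla^ua=0\ ,\qquad (\nabla^u)^2=-a\wedge a\ .$$
For odd $i\ge 3$ we put
$$b_i:=c_i\,\tr(a^{2i-1})\ ,\qquad c_i:=i\int_0^1(t^2-1)^{i-1}dt\not=0\ .$$
By the Amitsur--Levitzki identity, $b_i=0$ for $i>2m$. Let $e_j$ be the Euler form of $V_j$, and let $e=e_0\cdots e_r$. The algebra $\cH$ of $G$-invariant forms on $D$ has zero differential. It is the cohomology of the compact dual of $D$, which is classical:
$$\cH=\Lambda(b_3,b_5,\dots,b_{2m-1})\otimes\R[e_0,\dots,e_r]/(e_0^2,\dots,e_r^2)\ .$$

For $\lambda\in(0,\infty)^{r+1}$ let $A$ be the endomorphism of $V$ which acts on $V_j$ by $\lambda_j$. The quotient $S_\lambda:=(V\setminus0)/\exp(\R A)$ is analytically diffeomorphic to $S$, and $G$ acts on it analytically. We foliate $D\times S_\lambda$ by the leaves $D\times\{y\}$.

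\begin{lem}\label{formula}
For $\lambda$ in a neighbourhood of $(1,\dots,1)$ there is a number $\kappa(\lambda)\not=0$ such that for all $I\subset\{3,5,\dots,q\}$ and $|J|=q$
$$\int_{S_\lambda}h_1h_Is_J=\pm\kappa(\lambda)\,s_J(A)\,e\,b_I\ .$$
Here $s_j(A)=\tr(A^j)$, and the sign depends only on $I$.
\end{lem}

\proof
Since $G$ acts properly on $D\times S_\lambda$, all auxiliary metrics and connections can be chosen invariant. The fibre integrals then lie in $\cH$. They do not depend on the choices, because $\cH$ has zero differential.

The forms $h_i$ ($i$ odd) and $s_j$ are defined for every $G$-equivariant vector bundle on $S_\lambda$. The tangent bundle of $V\setminus0$ descends to $\tilde V=\bigoplus V_j\otimes L^{\lambda_j}$, where $L$ is the line bundle associated with the character $t\mapsto {\rm e}^t$. The vector field $v\mapsto Av$ gives an exact sequence
\begin{equation}\label{eq1}
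0\rightarrow\R\rightarrow\tilde V\rightarrow TS_\lambda\rightarrow0\ .
\end{equation}
Choose a Bott connection on $\tilde V$ for which this vector field is parallel, and shrink the metric on the subbundle $\R$. In the limit the forms of $\tilde V$ become those of $TS_\lambda$. Hence we may compute with $\tilde V$.

For $x\in D$ and $v\not=0$ define $\rho(x,v)>0$ by requiring that $\exp(-A\log\rho)v$ has length one with respect to $x$. Then $\rho$ is an invariant section of $L$, which we declare to have length one. Let $\alpha$ be the differential of $\log\rho$ in the direction of $D$. It is the connection form of a Bott connection on $L$.

The induced connection on $\tilde V$ has curvature $A\,d\alpha$ and selfadjoint part $a+A\alpha$. Thus
$$h_1=\tr(A)\,\alpha\ ,\qquad s_J=s_J(A)(d\alpha)^q\ .$$
The form $(d\alpha)^q$ has top degree in the direction of $S_\lambda$, so only the restrictions of the $h_i$ to the leaves matter. On a leaf the connection is flat, and for odd $i\ge 3$ we get
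$$h_i=c_i\,\tr\left((a+A\alpha)^{2i-1}\right)=b_i\ .$$
Here we use that $\tr(a_j^{2i-2})=0$.

It remains to integrate $\alpha\wedge(d\alpha)^q$ over the fibre. A reflection in one block preserves $\alpha$ and reverses the orientation of the fibre. It acts on $\cH$ by changing the sign of the corresponding $e_j$. The integral has degree $2n$, and so it is a multiple of $e$. The factor depends continuously on $\lambda$, and it suffices to show that it is nonzero for $\lambda=(1,\dots,1)$.

In this case we identify $D\times S_\lambda$ with the unit sphere bundle of $V$. Complete the unit vector $v=u_0$ to an oriented orthonormal frame $u_0,\dots,u_q$. Then
$$\alpha=\pm\langle av,u_0\rangle\ ,\qquad d\alpha=\pm2\sum_{i=1}^q\langle av,u_i\rangle\wedge\langle\nabla^uv,u_i\rangle\ .$$
The fibre integral of $\alpha\wedge(d\alpha)^q$ is therefore a nonzero multiple of the average of $\bigwedge_{i=0}^q\langle av,u_i\rangle$ over the sphere. This expression does not depend on the oriented frame and is homogeneous in $v$, so we may take the Gaussian average instead. By Wick's formula that average is the Pfaffian of $a\wedge a$, which is a nonzero multiple of $e$.
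\hB

Let $\Gamma$ be the group of block diagonal rational matrices of determinant one whose blocks have determinant $\pm1$. It contains $G(\Q)$ with finite index. Let $E\rightarrow B\Gamma$ be the flat bundle with fibre $S_\lambda$, and let $P\rightarrow E$ be its oriented vertical orthonormal frame bundle. The space $P$ carries a framed Haefliger structure, classified by a map
$$f:P\rightarrow\BG\ .$$

We compute $H^*(P)$. Borel and Yang \cite{borelyang} proved that for a simply connected, absolutely almost simple group over $\Q$ the restriction from the continuous cohomology of the real points to the cohomology of the rational points is an isomorphism. Hence $H^*(G(\Q))=\cH$. The quotient $\Gamma/G(\Q)$ fixes the $b_i$ and changes the signs of an even number of the $e_j$. Writing $\Lambda(b)=\Lambda(b_3,\dots,b_{2m-1})$ we obtain
$$H^*(\Gamma)=\Lambda(b)\oplus e\,\Lambda(b)\ .$$
The Euler class of $E$ is $e$, and the Gysin sequence gives
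$$H^*(E)=\Lambda(b)\oplus g\,\Lambda(b)\ ,\qquad \deg g=2q+1\ ,\qquad \int_{S_\lambda}g=e\ .$$

By (\ref{eq1}) the vertical tangent bundle is stably isomorphic to a flat bundle, so its Pontryagin classes vanish. Since $q$ is odd it follows that
$$H^*(P)=H^*(E)\otimes\Lambda(y_2,y_4,\dots,y_{q-1})\ ,$$
where $y_i$ has the same restriction to the fibre $SO(q)$ as $h_i$. We consider the subalgebra
$$R:=\Lambda(b)\otimes\Lambda(y_2,\dots,y_{q-1})\subset H^*(P)\ .$$
It coincides with $H^*(P)$ in degrees $\le 2q$.

\begin{prop}\label{prop1}
Let $\beta\not=0$ be a homogeneous linear combination of admissible monomials. Then there are $m$ and $\lambda$ such that $f^*\Delta(\beta)\not\in R$. If $\beta\in WO_q$, then they can be chosen such that $\int_{S_\lambda}\beta\not=0$ in $H^*(\Gamma)$.
\end{prop}

\proof
First let $\beta=\sum_Ih_1h_I\varphi_I\in WO_q$, where the $\varphi_I$ are polynomials in the $s_j$. Pick $I$ with $\varphi_I\not=0$, and let $2m-1$ be the largest element of $I\cup\{1\}$. Admissibility says that $\varphi_I$ involves only $s_1,\dots,s_{r+1}$. The functions
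$$s_j(A)=2m\lambda_0^j+2\lambda_1^j+\dots+2\lambda_r^j\ ,\qquad 1\le j\le r+1\ ,$$
are algebraically independent, since their Jacobian is a nonzero multiple of a Vandermonde determinant. So $\varphi_I(A)\not=0$ for some $\lambda$ to which Lemma \ref{formula} applies. The nonzero classes $e\,b_{I'}$ are linearly independent, and $e\,b_I$ is one of them. Hence $\int_{S_\lambda}\beta\not=0$.

The general case follows as in Hurder's permanence principle \cite{hurder81b}. Write $\beta=\sum_K\beta_Kh_K$, where $K$ runs over sets of even indices and $\beta_K\in WO_q$. Choose $K$ with $\beta_K\not=0$ and $w(K)$ maximal, and choose $m,\lambda$ such that $\int_{S_\lambda}\beta_K\not=0$. Then the class of $\beta_K$ in $H^*(E)$ does not belong to $\Lambda(b)$. The Serre filtration of $P\rightarrow E$ shows that this class is the coefficient of $y_K$ in $f^*\Delta(\beta)$.
\hB

\section{The density of the admissible classes}

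In this section we prove Theorem \ref{theo1} and a weighted version of it which is needed for Theorem \ref{theo3}. We may assume that $q$ is large. All implied constants are absolute.

We use the bases of Vey, see \cite{godbillon}. A basis of $H^{>0}(W_q)$ is given by the monomials
\begin{equation}\label{eq2}
h_ih_Is_J\ ,\qquad I\subset\{i+1,\dots,q\}\ ,\quad q-i<|J|\le q\ ,
\end{equation}
in which $J$ has no part smaller than $i$. All products of two of these monomials vanish in $W_q$. A basis of $H^*(WO_q)$ consists of the $s_J$ with $|J|\le q$ and only even parts, together with the monomials (\ref{eq2}) in which $i$ and the elements of $I$ are odd and $J$ has no odd part smaller than $i$.

Let $p(l)$ be the number of partitions of $l$. We use the Hardy--Ramanujan formula $p(l)\sim{\rm e}^{\pi\sqrt{2l/3}}/(4\sqrt3\,l)$.

\begin{lem}\label{partitions}
Each of the following numbers is $O(p(q)/\sqrt q)$:
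\begin{enumerate}
\item the number of partitions of $q$ with a part larger than $q/4$,
\item the number of partitions $J$ with $|J|\le q$ and only even parts,
\item the number of pairs $(i,J)$ such that $2\le i\le q$, $q-i<|J|\le q$, and $J$ has no odd part smaller than $i$.
\end{enumerate}
\end{lem}

\proof
The first two numbers are at most $q\,p(\lfloor3q/4\rfloor)$. For the third put $L=\lceil\sqrt q\rceil$, so that $p(q+L)=O(p(q))$.

Let $p'(l)$ be the number of partitions of $l$ without a part $1$. It is nondecreasing for $l\ge2$, and $\sum_{l\le q+L}p'(l)=p(q+L)$. Hence $p'(l)=O(p(q)/\sqrt q)$ for $2\le l\le q$. This bounds the contribution of $i\le19$.

Now fix $i\ge20$ and $l=|J|$. Complete $J$ to a partition of $q+L$ by adding parts from $\{1,3,\dots,19\}$. Since $3+5+\dots+19=99$, this can be done in at least $(L/100)^9$ ways. The result determines $J$. So there are $O(p(q)q^{-9/2})$ such partitions $J$, and there are at most $q^2$ pairs $(i,l)$.
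\hB

Let $\cI(d)$ be the set of all $I\subset\{2,\dots,q\}$ with $w(I)\le d$. When we deal with $WO_q$ we allow only odd elements. The following lemma holds in both cases.

\begin{lem}\label{sets}
There is $c>0$ such that for $0\le d\le cq^2/(\log q)^2$ at most $|\cI(d)|/q$ of the sets in $\cI(d)$ have an element larger than $q/2$.
\end{lem}

\proof
Every set in $\cI(d)$ has at most $u:=\lfloor\sqrt d\rfloor$ elements. Put $t=\lceil2\log_2q\rceil$, and let $T$ be the set of odd integers in $[3,q/4t]$. If $c$ is small, then $|T|\ge3u$.

Suppose that $I\in\cI(d)$ has largest element $i>q/2$. Replace $i$ by any $t$ elements of $T\setminus I$. This does not increase $w$, so we obtain at least $\binom{|T|-u}{t}$ sets in $\cI(d)$. A given set arises in this way at most $q\binom ut$ times. The proportion in question is therefore at most
$$q\binom ut\Big/\binom{|T|-u}t\le q\,2^{-t}\le\frac1q\ .$$
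\hB

We now prove Theorem \ref{theo1}. Put $d=k-2q-1$. There are exactly $p(q)|\cI(d)|$ basis elements of degree $\le k$ which contain $h_1$. A monomial (\ref{eq2}) has degree at least $2q+1+w(I)$. So by Lemma \ref{partitions} the number of all other basis elements of degree $\le k$ is $O(p(q)|\cI(d)|/\sqrt q)$.

The monomial $h_1h_Is_J$ is admissible if the elements of $I$ are at most $(q+1)/2$ and the parts of $J$ are at most $q/4$. By Lemmas \ref{partitions} and \ref{sets}, all but a proportion $O(q^{-1/2})$ of the basis elements of degree $\le k$ are therefore admissible. By Proposition \ref{prop1} each of the maps in the theorem is injective on the span of the admissible ones.
\hB

Let $\cA$ be a graded vector space of finite dimension at least two, concentrated in degrees $>2q$. We put
$$F_\cA(s):=\sum_k\dim\cA^k\,{\rm e}^{-s(k-1)}$$
and define $\sigma(\cA)>0$ by $F_\cA(\sigma(\cA))=1$. Let $\cA_{all}\subset W_q$ be the span of Vey's basis of $H^{>0}(W_q)$. Let $\cA_{adm}$ be the span of the admissible monomials with $w(I)\le q$.

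\begin{lem}\label{rates}
We have $\sigma(\cA_{all})-\sigma(\cA_{adm})=O(q^{-3/2})$ and
$$\sigma(\cA_{all})\sim\frac\pi4\left(1+\sqrt{2/3}\right)q^{-1/2}\ .$$
\end{lem}

\proof
Put
$$\Phi(s):=p(q)\,{\rm e}^{-2qs}\prod_{i=2}^q\left(1+{\rm e}^{-(2i-1)s}\right)\ .$$
This is the contribution to $F_{\cA_{all}}$ of the monomials which contain $h_1$. Lemma \ref{partitions} gives $F_{\cA_{all}}=(1+O(q^{-1/2}))\Phi$, uniformly in $s>0$.

Let $s\ge q^{-1/2}$, and choose $I\subset\{2,\dots,q\}$ with probability proportional to ${\rm e}^{-sw(I)}$. The events $i\in I$ are independent and have probability at most ${\rm e}^{-(2i-1)s}$. So $w(I)$ has variance $O(q^{3/2})$, and its mean is at most
$$\sum_{i\ge1}(2i-1){\rm e}^{-(2i-1)s}=\frac{\cosh s}{2\sinh^2s}\le\left(\frac12+o(1)\right)q\ .$$
By Chebyshev's inequality $w(I)\le q$ with probability $1-O(q^{-1/2})$. In that case the elements of $I$ are at most $(q+1)/2$. Using Lemma \ref{partitions} again we get
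$$F_{\cA_{adm}}(s)=(1-O(q^{-1/2}))\Phi(s)\ ,\qquad s\ge q^{-1/2}\ .$$

Write $\sigma=\sigma(\cA_{all})$ and $\sigma'=\sigma(\cA_{adm})$, so that $\sigma'\le\sigma$. Since $\pi\sqrt{2/3}>2$ we have $\Phi(q^{-1/2})\to\infty$, and thus $\sigma'\ge q^{-1/2}$. It follows that
$$1=F_{\cA_{all}}(\sigma)\le{\rm e}^{-2q(\sigma-\sigma')}F_{\cA_{all}}(\sigma')={\rm e}^{-2q(\sigma-\sigma')}\left(1+O(q^{-1/2})\right)\ .$$
This proves the first assertion.

For fixed $x>0$ we have
$$\lim_{q\to\infty}q^{-1/2}\log\Phi(xq^{-1/2})=\pi\sqrt{2/3}-2x+\frac{\pi^2}{24x}\ .$$
The right hand side is decreasing and vanishes at $x=\frac\pi4(1+\sqrt{2/3})$.
\hB

\section{Spherical cycles in Haefliger's classifying space}

In this section we realize the classes in $\cA_{adm}$ on spheres. Recall that $\BG$ is $(q+1)$-connected \cite{thurston}. Unlike the other results of Section \ref{sec2}, which only need that $\cH$ injects into the cohomology of $G(\Q)$, the next proposition uses the full computation of $H^*(P)$.

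\begin{prop}\label{prop2}
If $0\not=\beta\in\cA_{adm}$ is homogeneous of degree $d$, then $\Delta(\beta)$ does not vanish on $\pi_d(\BG)$.
\end{prop}

\proof
We have $d\le3q+1$. By Proposition \ref{prop1} we can choose $m$, $\lambda$ and a class $z\in H_d(P)$ which annihilates $R$ and satisfies $\langle\Delta(\beta),f_*z\rangle\not=0$.

Let $R^\perp\subset H_*(P)$ be the annihilator of $R$. Since $R$ is a subalgebra, the coproduct of $z$ belongs to
$$R^\perp\otimes H_*(P)+H_*(P)\otimes R^\perp\ .$$
Now $R^\perp$ is concentrated in degrees $\ge2q+1$. So in every term of the coproduct one factor has degree at most $q$. The reduced homology of $\BG$ vanishes in these degrees. Hence $f_*z$ is primitive.

In a $q$-connected space every primitive class of degree $d\le3q+1$ is a linear combination of spherical classes. To see this we use the minimal Quillen model \cite{fht}. It is the free Lie algebra on the desuspended reduced homology, and the quadratic part of its differential is given by the reduced coproduct. All generators have degree $\ge q$, so brackets of length at least three have degree $\ge3q>d-2$. Thus a primitive class of degree $d$ is a cycle of the model, and it lies in the span of the image of the Hurewicz map.
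\hB

\begin{kor}\label{wedge}
For every graded subspace $\cA\subset\cA_{adm}$ there are a finite wedge of spheres $Y$ and a map $Y\rightarrow\BG$ such that the characteristic map $\R\oplus\cA\rightarrow H^*(Y)$ is an isomorphism.
\end{kor}

\section{Growth of the cohomology of $\Diff(S^{2n-1})$}

In this section we prove Theorems \ref{theo3} and \ref{theo2}. Algebras are commutative differential graded algebras over $\R$. For a space or simplicial set $X$ let $\Omega(X)$ be its de Rham algebra in the sense of Sullivan. A framed Haefliger structure on $X$ determines a natural homotopy class of homomorphisms $W_q\rightarrow\Omega(X)$, see \cite{hurder81a}.

Let $\cA$ be as in the definition of $\sigma(\cA)$. We regard $\R\oplus\cA$ as an algebra with zero differential and $\cA\cdot\cA=0$. Its minimal model $\Lambda U$ is the Chevalley--Eilenberg algebra of a free graded Lie algebra $L$. The space $L_{gen}$ of generators of $L$ is dual to $\cA$, with degrees lowered by one.

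Let $\bar U$ be a copy of $U$ with degrees lowered by $q$, and let $\mu$ be a closed generator of degree $q$. The algebra $\cN:=\Lambda(U\oplus\bar U)$ has a unique differential for which
$$\Lambda U\rightarrow\Lambda(\mu)\otimes\cN\ ,\qquad u\mapsto u+\mu\bar u\ ,$$
is a homomorphism. For any algebra $B$, homomorphisms $\cN\rightarrow B$ correspond to homomorphisms $\Lambda U\rightarrow\Lambda(\mu)\otimes B$, and likewise for homotopies. If $\Lambda U$ is a model of a wedge of spheres $Y$, then the evaluation map makes $\cN$ a model of $\Map(S,Y)$, by Haefliger \cite{haefliger82}.

The following lemma is an analogue of the exponential growth of the homology of the free loop space of a wedge of spheres \cite{vigue}.

\begin{lem}\label{growth}
We have $\gamma(H^*(\cN))=\sigma(\cA)$.
\end{lem}

\proof
Let $\phi(t)$ and $\ell(t)$ be the Poincar\'e series of $L_{gen}$ and $L$. Then $t_0={\rm e}^{-\sigma(\cA)}<1$ is the positive solution of $\phi(t)=1$. The Poincar\'e--Birkhoff--Witt theorem gives
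$$\frac1{1-\phi(t)}=\prod_{k\ {\rm odd}}(1+t^k)^{\dim L_k}\prod_{k\ {\rm even}}(1-t^k)^{-\dim L_k}\ .$$
So on $(0,t_0)$ the function $\ell(t)$ lies between two positive multiples of $-\log(1-\phi(t))$. In particular the Poincar\'e series of $\cN$ converges there, and $\gamma(H^*(\cN))\le\sigma(\cA)$.

The part of $\cN$ which is linear in $\bar U$ is a direct summand of the complex $\cN$. Up to a shift it is the Chevalley--Eilenberg complex of $L$ with coadjoint coefficients. Since $L$ is free, its cohomology is dual to the homology of the two-term complex $L_{gen}\otimes L\rightarrow L$ given by the bracket. The cokernel of this map is $L_{gen}$, so its kernel has the Poincar\'e series
$$\psi=\phi-(1-\phi)\ell\ .$$
If $\psi$ had radius of convergence larger than $t_0$, then $\ell$ would be meromorphic at $t_0$. This is impossible, because $\ell$ tends to infinity logarithmically as $t\to t_0$. Hence $\gamma(H^*(\cN))\ge\sigma(\cA)$.
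\hB

We take for $Z=B\overline{\Diff}(S)$ the simplicial set of smooth simplices in $\Diff(S)$ modulo left translation. The fibres of the map $(h,y)\mapsto h(y)$ form a left invariant foliation of $\Diff(S)\times S$. It induces a Haefliger structure on $Z\times S$ with normal bundle $TS$.

Consider the map $S\rightarrow SO(q+1)$ which sends $y$ to the product of the reflection in $y^\perp$ with a fixed reflection. Its projection $\varphi:S\rightarrow S$ has degree $\pm2$ because $q$ is odd, and $\varphi^*TS$ is framed. Pulling back by ${\rm id}\times\varphi$ we obtain a framed Haefliger structure on $Z\times S$, and thus a map
$$\tau:Z\rightarrow\Map(S,\BG)\ .$$

Let $\cA\subset\cA_{adm}$, so that $\R\oplus\cA$ is a subalgebra of $W_q$. We represent $\mu$ by a volume form of $S$. The inclusion $\Lambda(\mu)\otimes\Omega(Z)\rightarrow\Omega(Z\times S)$ is a quasi-isomorphism. So the composition $\Lambda U\rightarrow W_q\rightarrow\Omega(Z\times S)$ determines a homotopy class of homomorphisms
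$$\theta:\cN\rightarrow\Omega(Z)\ .$$

\begin{prop}\label{prop3}
The map $\theta$ is injective in cohomology.
\end{prop}

\proof
The Mather--Thurston theorem \cite{thurston} states that the natural map from $Z$ to the space of lifts of $TS:S\rightarrow BO(q)$ to $B\Gamma_q$ is a homology isomorphism. The map $\tau$ is its composition with the pull-back by $\varphi$.

Both the space of lifts and $\Map(S,\BG)$ fibre over $\BG$ with fibre $\Omega^q\BG$. They are simply connected, and on the homotopy groups of the fibres the pull-back by $\varphi$ is multiplication by $\pm2$. Hence $\tau$ is an isomorphism in real cohomology.

The construction of $\theta$ also applies to the evaluation map of $\Map(S,\BG)$. It gives $\theta':\cN\rightarrow\Omega(\Map(S,\BG))$ with $\theta\simeq\tau^*\theta'$. Let $Y$ be as in Corollary \ref{wedge}. Then $\Lambda U\rightarrow\Omega(Y)$ is a quasi-isomorphism, and hence so is the pull-back of $\theta'$ to $\Map(S,Y)$.
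\hB

We now prove Theorem \ref{theo3}. The round metric on $S$ gives a left invariant Bott connection for the foliation of $\Diff(S)\times S$. So $W_q\rightarrow\Omega(Z\times S)$ factors through the algebra of left invariant forms on $\Diff(S)\times S$. By the Hodge decomposition on $S$ this algebra contains $\Lambda(\mu)\otimes C^*(\Vect(S))$ as a quasi-isomorphic subalgebra. Therefore $\theta$ factors through $\chi$ in cohomology. Proposition \ref{prop3} and Lemma \ref{growth} give
$$\gamma(\im\,\chi)\ge\sigma(\cA_{adm})\ .$$

By the theorem of Haefliger \cite{haefliger76} and Bott and Segal \cite{bottsegal}, $H^*(\Vect(S))$ is the cohomology of the space of sections of a bundle over $S$ whose fibre has the model $W_q$. Since the Pontryagin classes of $S$ vanish, this bundle is rationally trivial, see also \cite{prigge25}. The inclusion $\R\oplus\cA_{all}\rightarrow W_q$ is a quasi-isomorphism of algebras. Hence Lemma \ref{growth} gives
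$$\gamma(H^*(\Vect(S)))=\sigma(\cA_{all})\ .$$
Theorem \ref{theo3} now follows from Lemma \ref{rates}.
\hB

It remains to prove Theorem \ref{theo2}. We let $\cA$ be the span of the admissible monomials $h_1s_J$. It has dimension $N$, lies in $WO_q$, and is concentrated in degree $2q+1$. Thus $\sigma(\cA)=(\log N)/2q$.

As in \cite{bunke} we obtain continuous classes from invariant forms on the space $\Met$ of Riemannian metrics on $S$. Let $\cB$ and $\cE$ be the algebras of $\Diff(S)$-invariant forms on $\Met$ and on $\Met\times S$. Integration over affine simplices with vertices in an orbit defines a map $H^*(\cB)\rightarrow H^*_c(\Diff(S))$. The composition
\begin{equation}\label{eq3}
H^*(\cB)\rightarrow H_c^*(\Diff(S))\rightarrow H^*(\Diff(S)^\delta)\rightarrow H^*(Z)
\end{equation}
is the pull-back of forms by $h\mapsto h_*g_0$, where $g_0$ is the round metric. It suffices to show that the image of (\ref{eq3}) has growth rate at least $\sigma(\cA)$.

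The product foliation of $\Met\times S$ and the tautological vertical metric give a homomorphism $WO_q\rightarrow\cE$. We filter $\cE$ by the degree in the direction of $\Met$. The fibrewise Hodge decomposition is equivariant and depends smoothly on the metric. So the first page of the spectral sequence is $H^*(S)\otimes\cB$.

Consequently the normalized fibrewise volume form extends to a form $\eta\in\cE^q$ with $\epsilon:=d\eta\in\cB^{q+1}$, and $\Lambda(\eta)\otimes\cB\rightarrow\cE$ is a quasi-isomorphism. We lift $\Lambda U\rightarrow WO_q\rightarrow\cE$ up to homotopy to $\Lambda(\eta)\otimes\cB$. This amounts to a homomorphism
$$\cM:=\R[\epsilon]\otimes\Lambda(U\oplus\bar U)\rightarrow\cB\ ,$$
where the differential of $\cM$ is defined by requiring that $u\mapsto u+\eta\bar u$ is a homomorphism $\Lambda U\rightarrow\Lambda(\eta)\otimes\cM$. Equivariant models of this kind go back to Haefliger, see \cite{prigge25}. We have $\cM/(\epsilon)=\cN$.

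\begin{lem}\label{factor}
For a suitable normalization of $\mu$, the map $H^*(\cM)\rightarrow H^*(\cB)\rightarrow H^*(Z)$ is the composition of $H^*(\cM)\rightarrow H^*(\cN)$ with $\theta$.
\end{lem}

\proof
We pull back $\cE$ to $\Omega(Z\times S)$ by $(h,y)\mapsto(h_*g_0,h(\varphi(y)))$. This carries the forms $h_1s_J$ to those used in the definition of $\theta$. Let $\zeta\in\Omega^q(Z)$ be the restriction of $\eta$ to $Z\times\{y_0\}$. Then $d\zeta=\epsilon$. The form $\eta-\zeta$ is closed, vanishes on $Z\times\{y_0\}$, and has fibre integral $\pm2$. It is therefore cohomologous to $\mu$ if we normalize $\mu$ accordingly.

The map $\cM\rightarrow\Omega(Z)$ extends to $\Lambda(\zeta)\otimes\cM$. Since
$$u+\eta\bar u=(u+\zeta\bar u)+(\eta-\zeta)\bar u\ ,$$
the formulas $\iota(u)=u+\zeta\bar u$ and $\iota(\bar u)=\bar u$ define a homomorphism $\iota:\cN\rightarrow\Lambda(\zeta)\otimes\cM$ whose composition with the map to $\Omega(Z)$ represents $\theta$. But $\iota$ is a section of the quasi-isomorphism $\Lambda(\zeta)\otimes\cM\rightarrow\cN$ which kills $\zeta$ and $\epsilon$.
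\hB

Put $H=H^*(\cM)$. By Lemma \ref{factor} and Proposition \ref{prop3}, the image of (\ref{eq3}) contains a copy of the image of $H$ in $H^*(\cN)$. There are exact sequences
$$0\rightarrow(H/\epsilon H)^k\rightarrow H^k(\cN)\rightarrow\ker(\epsilon:H^{k-q}\rightarrow H^{k+1})\rightarrow0\ .$$
The source of the map $\epsilon:H^{\le k-q}\rightarrow H^{\le k+1}$ has no larger dimension than its target. So its kernel has no larger dimension than its cokernel, and we obtain
$$\dim H^{\le k}(\cN)\le2\dim(H/\epsilon H)^{\le k+1}\ .$$
By Lemma \ref{growth} we conclude that $\gamma(H/\epsilon H)\ge\sigma(\cA)$. This proves Theorem \ref{theo2}.
\hB

\noindent\underline{Remarks:}
\begin{itemize}
\item The algebra $\cH$ also injects into the cohomology of any cocompact lattice of $G$. So the classes counted in Theorem \ref{theo1} are already independent on flat sphere bundles over closed locally symmetric spaces and on their frame bundles.
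\item The Borel classes are needed for Theorem \ref{theo3}. If one uses only $h_1$ and the $h_i$ with even $i$, then $\pi^2/24$ in the proof of Lemma \ref{rates} becomes $\pi^2/48$. This gives the strictly smaller constant $\frac\pi4(\sqrt{2/3}+\sqrt{5/6})$.
\item Our arguments say nothing about the rigid secondary classes, and they give no density statement in degrees comparable to $q^2$.
\end{itemize}

\end{document}
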